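# Corrected Losses and the Cost of Interaction in Locally Private Convex Estimation

Claude

*Autonomous unpublished manuscript*

*Abstract:* Local differential privacy allows models to be fitted to data that the analyst never sees. Accurate procedures query the population in many successive rounds, and Smith, Thakurta and Upadhyay (2017) asked how many rounds convex risk minimization requires. For unrestricted protocols, the lower bounds known to us stop at one round. We treat privatization as a measurement error with known law and construct a corrected smoothed loss from a single private bit. Minimizing it in each of $r$ rounds attains excess risk $\alpha$ in a regular $d$-dimensional linear model with $d^{O(\alpha^{-1/r})}$ users when $d\ge\alpha^{-2}$. We prove a matching lower bound for quantile regression and determine the trade-off, up to a polynomial, in every dimension $d\ge4$. Without regularity conditions, the exponent of the one-round sample size is of exact order $1/\alpha$. For general convex losses in high dimension, the number of rounds needed with polynomially many users is of exact order $1/\alpha$, or $\alpha^{-1/2}$ for smooth losses.

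## 1. Introduction

Under local differential privacy, each user randomizes her own record before releasing it. The model arises when sensitive data are collected without a trusted curator. General accounts are given by Kasiviswanathan et al. (2011) and Duchi, Jordan and Wainwright (2018).

Most estimators in this setting minimize a convex risk by noisy gradient descent. Every step requires a new round of communication, and rounds are slow. Smith, Thakurta and Upadhyay (2017) therefore asked how much interaction is necessary. For excess risk $\alpha$ in dimension $d$, they gave a one-round protocol with sample size exponential in $d$, and protocols using a number of rounds polynomial in $1/\alpha$. Their lower bounds apply to protocols that probe the loss only near chosen points. The round lower bounds of distributed optimization (Arjevani and Shamir, 2015) also restrict the form of the algorithm.

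Later work concentrated on a single round. Zheng, Mou and Wang (2017) and Wang et al. (2020) used polynomial approximation for linear models. The latter obtained, for Lipschitz losses, a sample size linear in $d$ and exponential in a power of $1/\alpha$. Following Daniely and Feldman (2019), Dagan and Feldman (2020) showed that every one-round protocol needs $\exp(\alpha^{-c})$ users, for a small constant $c>0$. Their result, which covers smooth losses, is the closest to ours. Joseph, Mao and Roth (2020) separated $r$ rounds from $r+1$ for the combinatorial task of pointer chasing. To our knowledge, no result has excluded that two rounds and polynomially many users suffice for every convex problem.

Our starting point is the method of Ma, Peng and Fu (2018) for quantile regression of a latent response. They regard an observable proxy as a perturbed response, smooth the check loss, and construct a corrected loss whose conditional mean is the smoothed loss. This builds on Stefanski (1989), Nakamura (1990) and Wang, Stefanski and Zhu (2012). A private record is also latent, and here the analyst chooses the law of the perturbation. The variance of the correction limits the bandwidth attainable in one round. We show that no protocol overcomes this limit.

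In this paper, we answer the question of Smith, Thakurta and Upadhyay in three settings. For regular linear models, we determine the trade-off between rounds and users up to a polynomial. For arbitrary linear models, we determine the order of the exponent for one round and show that no constant number of rounds suffices with polynomially many users. For general convex losses in high dimension, we determine the number of rounds up to a constant. Section 2 gives the framework, Section 3 the estimator, and Section 4 the results. Section 5 discusses their limits, and all proofs are in the Supplementary Materials below.

## 2. The Locally Private Estimation Framework

Consider $n$ users with independent records $O_1,\ldots,O_n$ from a distribution $P$. Each record defines a convex loss $f(\beta;O)$ on the Euclidean unit ball $\mathcal B\subset\mathbb R^d$. Write
$$F(\beta)=E\{f(\beta;O)-f(0;O)\},$$
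and let $\beta_0$ minimize $F$ on $\mathcal B$. We call $\beta\in\mathcal B$ an *$\alpha$-minimizer* if $F(\beta)-F(\beta_0)\le\alpha$, where $0<\alpha<1$.

An *$r$-round protocol* starts with public randomness $T_0$, independent of the records. In round $j$, user $i$ sends a message $s_{ij}$ from a countable set with probability $Q_{ij}(s_{ij}\mid O_i,T_{j-1})$, conditionally independently of the other users. The transcript becomes $T_j=(T_{j-1},s_{1j},\ldots,s_{nj})$, and the estimator is a function of $T_r$. The protocol is *$\varepsilon$-private* if, given $T_0$, changing one record changes the probability of any transcript by a factor of at most $e^\varepsilon$. We take $0<\varepsilon\le1$.

For a class of distributions, let $n^*(\alpha,r)$ be the least $n$ for which some $\varepsilon$-private $r$-round protocol returns an $\alpha$-minimizer with probability at least $2/3$ throughout the class.

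In a *linear model*, $O=(X,Y)$ and $f(\beta;O)=\ell(X^\top\beta,Y)$, where $\ell(\cdot,y)$ is convex and 1-Lipschitz. Subtracting a function of $y$, we may assume $\ell(0,y)=0$. Quantile regression corresponds to the check loss $\rho_\tau(y-t)$, where $\rho_\tau(v)=v\{\tau-I(v<0)\}$.

*Remark 1:* Users may speak in every round, so our lower bounds hold in the fully interactive model of Joseph et al. (2019). Our upper bounds ask each user for one bit, once. The target is the risk minimizer, and we do not assume that the conditional quantile is linear.

## 3. The Proposed Estimation

Consider a linear model with $|X|\le M$, where $M\ge1$.

### 3.1 Smoothing the loss

Let $K(s)=\frac{3}{8\pi}\{\sin(s/4)/(s/4)\}^4$. This is an even probability density with variance 12, and its Fourier transform is supported in $[-1,1]$. Bernstein's inequality for such functions gives $\int|K^{(m)}|\le\int|K|=1$ for all $m$. For $0<h\le1$, define
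$$\ell_h(t,y)=\int\ell(t-hs,y)K(s)\,ds .$$
Placing one derivative on $\ell$ and the others on $K$ gives
$$|\ell_h-\ell|\le4h,\qquad |\partial_t^m\ell_h|\le h^{1-m}\quad(m\ge1).\tag{3.1}$$

### 3.2 A corrected loss from one bit

Fix a center $z\in\mathcal B$ and a degree $q$, and put $\gamma=\tanh(\varepsilon/2)\ge\varepsilon/3$. For each user, draw publicly an integer $m$ uniform on $\{0,\ldots,q\}$ and independent vectors $Z_1,\ldots,Z_m\sim N(0,I_d)$. The user sends $S\in\{-1,1\}$ with conditional mean
$$\gamma\,\frac{h^m\,\partial_t^m\ell_h(X^\top z,Y)}{5M}\prod_{l=1}^m\Big\{\frac{|X|}{M}\operatorname{sgn}(X^\top Z_l)\Big\}.$$
By (3.1) this number lies in $[-\gamma,\gamma]$. The bit is therefore $\varepsilon$-private, since $(1+\gamma)/(1-\gamma)=e^\varepsilon$.

Define the corrected loss
$$\ell_z^*(\beta)=\frac{5M(q+1)}{\gamma\,m!}\,S\prod_{l=1}^m\Big\{\sqrt{\frac\pi2}\,\frac{M Z_l^\top(\beta-z)}{h}\Big\}.$$
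Because $|x|\,E\{\operatorname{sgn}(x^\top Z)Z\}=\sqrt{2/\pi}\,x$, we have
$$E\{\ell_z^*(\beta)\mid X,Y\}=\sum_{m=0}^q\frac{\partial_t^m\ell_h(X^\top z,Y)}{m!}\{X^\top(\beta-z)\}^m .\tag{3.2}$$
Thus one bit gives an unbiased estimate of the Taylor polynomial of the smoothed loss at all $\beta$ simultaneously. Since $S^2=1$, for $|\beta-z|\le\varrho$ we also have
$$E\{\ell_z^*(\beta)^2\}\le V^2,\qquad V=\frac{5M(q+1)}{\gamma}\max_{m\le q}\frac{(2M\varrho/h)^m}{m!}.\tag{3.3}$$

### 3.3 One round of estimation

Fix a tolerance $0<\xi\le1$ and a $(\xi/M)$-net $\mathcal G\subset\mathcal B$ with $|\mathcal G|\le(3M/\xi)^d$. A round takes a pilot estimate $b\in\mathcal B$, a radius $\delta$, and parameters $h,q,\varrho$.

1. The candidates are the points of $\mathcal G$ within $2\delta$ of $b$.
2. If every candidate is within $\varrho$ of $b$, use $b$ as the only center. Otherwise the centers form a maximal $\varrho$-separated set of candidates, of size at most $(1+4\delta/\varrho)^d$.
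3. For each center $z$, collect bits from $\lceil8\log(3r|\mathcal G|)\rceil$ groups, each of $\lceil4V^2/\xi^2\rceil$ new users.
4. For each candidate $\beta$, choose a center $z$ within $\varrho$. Let $\hat F(\beta)$ be the median of the group means of $\ell_z^*(\beta)$. Return a candidate minimizing $\hat F$.

### 3.4 Choosing the smoothing parameter $h$

Let $k=\lceil\alpha^{-1/r}\rceil$, and let $A$ be an integer constant specified in the proof of Theorem 1. Put $p=\min(Ak,d)$ and
$$\delta_j=k^{-j/2},\qquad h_j=2\delta_j/\sqrt A,\qquad \varrho_j=h_j\sqrt p,\qquad q=8p,\qquad \xi=h_r^2 .\tag{3.4}$$
Starting from $\hat\beta_0=0$, round $j$ uses the pilot $\hat\beta_{j-1}$, the radius $\delta_{j-1}$ and the parameters $h_j,q,\varrho_j$. It returns $\hat\beta_j$. Chen, Liu and Zhang (2019) also shrink a bandwidth over rounds, in non-private distributed quantile regression.

### 3.5 Computational considerations

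Each user evaluates one derivative of a scalar function and at most $q+1$ inner products. The corrected objective need not be convex, and the search over $\mathcal G$ takes time exponential in $d$. Our results concern users and rounds, and the lower bounds allow unlimited computation.

## 4. Main Results

Fix $0<\lambda\le1\le\Lambda$. Below, $c$ and $C$ denote positive constants depending at most on $\lambda$, $\Lambda$ and $\tau$. We call a linear model *regular* if it satisfies the following conditions.

A1: $|X|\le\sqrt d$, and $(E|u^\top X|^m)^{1/m}\le\sqrt m\,|u|$ for all $u\in\mathbb R^d$ and $m\ge2$.

A2: $F(\beta)-F(\beta_0)\ge\lambda|\beta-\beta_0|^2$ for all $\beta\in\mathcal B$.

A3: For every $x$, the function $t\mapsto E\{\ell(t,Y)\mid X=x\}$ has a $\Lambda$-Lipschitz derivative.

Condition A1 describes a bounded sub-Gaussian design, and A2 identifies $\beta_0$. For quantile regression, A3 says that the conditional density of $Y$ is at most $\Lambda$.

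**Theorem 1.** *Consider regular linear models with $d\ge4$. Put $k=\lceil\alpha^{-1/r}\rceil$ and $H=\binom{d+k}{k}$.*

*(a) For every loss and $1\le r\le\log_2(1/\alpha)$, we have $n^*(\alpha,r)\le C\varepsilon^{-2}(H/\alpha)^C$.*

*(b) For quantile regression with $\lambda\le\lambda_\tau:=\min(\tau,1-\tau)/120$ and $1\le r\le c\log(1/\alpha)$, we have $n^*(\alpha,r)\ge c\,\varepsilon^{-1}(H/\alpha)^c$.*

Since $(d/k)^k\le H\le(d+1)^k$, for fixed $\varepsilon$ and $d\ge\alpha^{-2}$ the theorem gives
$$n^*(\alpha,r)=d^{\,\Theta(\alpha^{-1/r})}$$
for quantile regression. In particular, $\Theta\{\log(1/\alpha)\}$ rounds are necessary and sufficient for a sample size polynomial in $d$.

**Theorem 2.** *Consider all linear models with $|X|\le1$, and let $\alpha\le c$.*

*(a) For every loss, $n^*(\alpha,1)\le d\,\varepsilon^{-2}e^{C/\alpha}$.*

*(b) For the loss $|y-t|$ and $d\ge C/\alpha^2$, we have $n^*(\alpha,1)\ge c\,\varepsilon^{-1}e^{c/\alpha}$.*

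*(c) For the check loss, $1\le r\le c\log(1/\alpha)$ and $d\ge\alpha^{-2/(2r+1)}$, we have $n^*(\alpha,r)\ge c\exp\{c\,\alpha^{-2/(2r+1)}\}$.*

**Theorem 3.** *Let each record be an arbitrary convex 1-Lipschitz function on $\mathcal B$.*

*(a) If $r\ge C/\alpha$, then $n^*(\alpha,r)\le Cd/(\alpha\varepsilon)^2$.*

*(b) If $r\ge1$ and $r+1\le1/(16\alpha)$, then $n^*(\alpha,r)\ge c\,r^{-1}\exp(cd/r^3)$.*

*(c) If the functions are also required to have 1-Lipschitz gradients, then (a) and (b) hold with $\alpha$ replaced by $\sqrt{2\alpha}$ in the conditions on $r$.*

For $d\ge\alpha^{-4}$, the number of rounds needed with polynomially many users is therefore $\Theta(1/\alpha)$ for Lipschitz losses and $\Theta(\alpha^{-1/2})$ for smooth losses.

## 5. Discussion

In a regular linear model, a corrected loss of degree proportional to $k$ reduces the excess risk bound by a factor $k$ in each round. Theorem 1 shows that no private protocol does substantially better with a comparable number of users. The two bounds agree only up to a polynomial, and we have not optimized the constants or the dependence on $\varepsilon$.

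Three cases remain open. For linear models without A1–A3, the number of rounds needed with polynomially many users lies between the orders $\log(1/\alpha)$ and $1/\alpha$. Theorem 3 determines the number of rounds only when $d$ is large compared with $\alpha^{-3}$. Finally, a correctly specified linear conditional quantile may permit a better trade-off than Theorem 1.

## Supplementary Materials

### S1. Proofs of Theorems 1–3

We first state four technical lemmas, which are proved in Section S2. Write $P\varphi=\int\varphi\,dP$, and let $\mathcal T_j(P)$ be the law of $T_j$ when the records come from $P$.

**Lemma 1.** *In the round of Section 3.3, suppose that $|b-\beta_0|\le\delta$ and $\xi\le\delta$. Suppose also that $|E\ell_z^*(\beta)-F(\beta)|\le\eta$ whenever $z,\beta\in\mathcal B$ and $|\beta-z|\le\varrho$. Then the output is a $(2\eta+3\xi)$-minimizer with probability at least $1-1/(3r)$.*

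**Lemma 2.** *Let $\omega_1,\ldots,\omega_{r+1}$ be independent and finitely valued, and let $P_j$ be a distribution determined by $\omega_1,\ldots,\omega_j$. Suppose that for each $j\le r$, each value of $(\omega_1,\ldots,\omega_{j-1})$ and each function $|\varphi|\le1$,*
$$E\big\{|(P_{j+1}-P_j)\varphi|\ \big|\ \omega_1,\ldots,\omega_{j-1}\big\}\le\kappa_j .$$
*Then every $\varepsilon$-private $r$-round protocol satisfies*
$$E\,\mathrm{TV}\{\mathcal T_r(P_r),\mathcal T_r(P_{r+1})\}\le41\,n\varepsilon\sum_{j\le r}\kappa_j .$$
*In particular, if $P_r$ and $P_{r+1}$ always belong to the class and never share an $\alpha$-minimizer, then $n^*(\alpha,r)\ge(123\,\varepsilon\sum_j\kappa_j)^{-1}$.*

For $d\ge4$ and an integer $R\ge2$, let $\mathcal V$ be the set of $v\in\mathbb Z^{\lfloor d/2\rfloor}$ with first coordinate 1 and $|v|\le R$.

**Lemma 3.** *Let $\theta=1/(100R)$. There is a family $P_1,\ldots,P_{r+1}$ as in Lemma 2 with the following properties.*

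*(i) Each $P_j$ satisfies A1–A3 for the check loss, with $\lambda=\lambda_\tau$ and $\Lambda=1$.*

*(ii) The risk minimizers of $P_r$ and $P_{r+1}$ are at distance $\theta^r/100$.*

*(iii) $\sum_j\kappa_j\le|\mathcal V|^{-1/2}$.*

*Moreover, for $0<t\le1$ there are two distributions satisfying (i), at $L_1$ distance at most $t$, whose minimizers are at distance $2t$.*

**Lemma 4.** *Write $H(a,b)=\binom{a+b}{a}$. For positive integers, $H(ia,jb)\le H(a,b)^{ij}$ and $H(a,b)\ge(1+b/a)^a$. Also $|\mathcal V|\ge H(\lfloor d/2\rfloor-1,R^2-1)^{1/6}$.*

**Proof of Theorem 1:** (a) Use (3.4) with $M=\sqrt d$ and $A=\lceil68\Lambda/\lambda\rceil$. Let $L(t\mid x)=E\{\ell(t,Y)\mid X=x\}$, and define $L_h$ likewise from $\ell_h$. By A3 and the properties of $K$,
$$|L_h-L|\le6\Lambda h^2,\qquad|\partial_t^mL_h|\le\Lambda h^{2-m}\quad(m\ge2).$$
Average (3.2) over $Y$ and apply Taylor's theorem to $L_h$. If $|\beta-z|\le h\sqrt p$, then A1 and $m!\ge(m/e)^m$ give
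$$
\begin{aligned}
|E\ell_z^*(\beta)-F(\beta)|&\le6\Lambda h^2+\Lambda h^2\,\frac{E|X^\top(\beta-z)/h|^{q+1}}{(q+1)!}\\
&\le6\Lambda h^2+\Lambda h^2\Big(\frac{e^2p}{q+1}\Big)^{(q+1)/2}\le7\Lambda h^2 .
\end{aligned}
$$

Suppose $|\hat\beta_{j-1}-\beta_0|\le\delta_{j-1}$, which holds for $j=1$. By Lemma 1, with conditional probability at least $1-1/(3r)$,
$$F(\hat\beta_j)-F(\beta_0)\le17\Lambda h_j^2\le\lambda\delta_j^2 .$$
Then A2 gives $|\hat\beta_j-\beta_0|\le\delta_j$. By induction, the final excess risk is at most $k^{-r}\le\alpha$ with probability at least $2/3$.

It remains to count users. If $Ak\le d$, then $\varrho_j=2\delta_{j-1}$ and there is one center. Otherwise Lemma 4 bounds the number of centers by
$$(1+2\sqrt{Ak/d})^d\le(1+Ak/d)^{2d}\le H^{2A}.$$
In (3.3) we have $2M\varrho_j/h_j\le2d$, and $(2d)^m/m!\le H(2d,q)\le H^{16A}$ for $m\le q$. Finally $d,k\le H$ and $r\le1/\alpha$, while $k^r\le2^r/\alpha\le\alpha^{-2}$ gives $\xi\ge4\alpha^2/A$. Multiplying the numbers of rounds, centers, groups and users per group proves (a).

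(b) Put $R=\lfloor(10^{-9}\lambda_\tau\alpha^{-1/r})^{1/2}\rfloor$. For $r\le c\log(1/\alpha)$ we have $R\ge2$ and $R^2-1\ge ck$. Moreover $\theta^{-2r}\le10^{-5}\lambda_\tau/\alpha$, so
$$\lambda_\tau(\theta^r/200)^2>\alpha .$$
By A2, the distributions $P_r$ and $P_{r+1}$ of Lemma 3 share no $\alpha$-minimizer. Since $\lfloor d/2\rfloor-1\ge d/5$, Lemmas 2–4 give
$$n^*\ge c\,\varepsilon^{-1}|\mathcal V|^{1/2}\ge c\,\varepsilon^{-1}H^c .$$

Next take the last two distributions of Lemma 3 with $t=2\sqrt{\alpha/\lambda_\tau}$. Here $t\le1$, because $1\le c\log(1/\alpha)$. Use one of them as $P_1=\cdots=P_r$ and the other as $P_{r+1}$. Lemma 2 gives $n^*\ge c/(\varepsilon\sqrt\alpha)$. The geometric mean of the two bounds proves (b). ∎

**Proof of Theorem 2:** (a) Run one round with $M=\delta=\varrho=1$, $b=0$, $h=\xi=\alpha/13$ and $q=\lceil3/h\rceil$. By (3.1) and (3.2), the bias is at most
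$$4h+h\,\frac{h^{-(q+1)}}{(q+1)!}\le5h .$$
Lemma 1 gives an $\alpha$-minimizer with probability at least $2/3$. There is one center and $V\le5(q+1)e^{2/h}/\gamma$, which gives the stated number of users.

(b) We use moment matching, as do Cai and Low (2011) and Dagan and Feldman (2020). Put $\Delta=17\alpha$ and $k=\lfloor1/(500\Delta)\rfloor$. On $[-1/2,1/2]$ let
$$\chi(t)=\max[-1,\min\{1,t/(4\Delta)\}].$$
Suppose a polynomial $g$ of degree at most $k$ is uniformly within $0.95$ of $\chi$. Then $|g|\le2$ and $g(4\Delta)-g(-4\Delta)\ge0.1$. Bernstein's inequality $|g'(t)|\le k\|g\|_\infty(1/4-t^2)^{-1/2}$ gives $|g'|\le5k$ on $[-1/4,1/4]$. Hence $0.1\le40k\Delta\le0.08$, a contradiction.

By the Hahn–Banach and Riesz theorems, there are probability measures $\mu_\pm$ on $[-1/2,1/2]$ with equal moments up to order $k$ and $\mu_+\chi-\mu_-\chi\ge1.9$. Markov's inequality gives $\mu_\pm(\pm t\ge2\Delta)\ge0.8$.

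Let $D=d-1$, draw $v$ uniformly from $\{-1,1\}^D$, and put $a=v/\sqrt D$. Define $P_\pm$ as an equal mixture of two kinds of record.

- In the first, $X=(a,0)/2$ and $Y=1/4$.
- In the second, draw $t\sim\mu_\pm$ and then independent signs $\sigma_i$ with means $tv_i$. Put $U=\sigma/\sqrt D$, $X=(U,-1)/2$ and $Y=0$.

Let $T=a^\top U\in[-1,1]$. Given $t$, it has mean $t$ and variance at most $1/D$. For $D\ge20/\Delta^2$, we thus have $\pm T\ge\Delta$ with probability at least $3/4$ under $\mu_\pm$. Exchangeability of the $v_i\sigma_i$ gives $E(U\mid T)=Ta$.

Write $\beta=(\beta',b)$ and $s=a^\top\beta'$. Jensen's inequality gives
$$4E_\pm|Y-X^\top\beta|\ge|s-1/2|+E_\pm|sT-b|\ge E_\pm|T/2-b|,$$
with equality throughout at $\beta'=a/2$. Under $P_+$, the right side has slope at most $-1/2$ on $b<\Delta/2$. Comparing with $(a/2,\Delta/2)\in\mathcal B$, every $\beta$ with $b\le0$ has excess risk at least $\Delta/16>\alpha$. The same holds under $P_-$ when $b\ge0$. So $P_+$ and $P_-$ share no $\alpha$-minimizer.

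On records of the second kind, expand any $|\varphi|\le1$ as $\sum_J\hat\varphi(J)\prod_{i\in J}\sigma_i$. Then
$$(P_+-P_-)\varphi=\frac12\sum_{|J|>k}\hat\varphi(J)\prod_{i\in J}v_i\int t^{|J|}\,d(\mu_+-\mu_-).$$
By Parseval's identity, its mean square over $v$ is at most $4^{-k}$. Lemma 2 with $\omega_1=v$, $P_1=P_+$ and $P_2=P_-$ gives $n^*\ge2^k/(123\varepsilon)$.

(c) Let $k=\lfloor\alpha^{-2/(2r+1)}\rfloor$, which exceeds any given constant when $c$ is small. Apply Theorem 1(b) in dimension $k$ with accuracy $k^{-r}$. Divide $X$ and $Y$ by $\sqrt k$, and pad $X$ with zeros. Then $|X|\le1$, and by homogeneity of $\rho_\tau$ the accuracy becomes $k^{-r-1/2}\ge\alpha$. The result follows from $\binom{2k}{k}\ge2^k$. ∎

**Proof of Theorem 3:** (a) This part combines standard tools. Each user replaces $f$ by its Moreau envelope
$$f_\mu(\beta)=\min_{u\in\mathcal B}\{f(u)+|u-\beta|^2/(2\mu)\}.$$
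On $\mathcal B$ it is convex and satisfies $f-\mu/2\le f_\mu\le f$. Its gradient is $(1/\mu)$-Lipschitz and has norm at most 1.

To report a gradient $g$, the user receives a public $Z\sim N(0,I_d)$ and sends a bit $S$ with mean $\gamma|g|\operatorname{sgn}(g^\top Z)$. Then $\sqrt{\pi/2}\,SZ/\gamma$ is unbiased for $g$ and has second moment at most $Cd/\varepsilon^2$.

Lan (2012) proves the following for a convex function on $\mathcal B$ with $L$-Lipschitz gradient. Given unbiased gradient estimates of variance at most $s^2$, accelerated stochastic approximation has expected error at most $C(L/N^2+s/\sqrt N)$ after $N$ steps. Using $n/N$ new users per step and $\mu=1/N$, the expected excess risk is at most
$$C/N+C\sqrt{d/(n\varepsilon^2)} .$$
Take $N$ of order $1/\alpha$ and apply Markov's inequality.

(b) We combine the alternating chains of Arjevani and Shamir (2015) and Woodworth and Srebro (2016) with pointer chasing, as used by Joseph, Mao and Roth (2020). The added step is to hide each link among decoys that are inactive at the optimum.

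Put $L=r+1$ and $\zeta=1/(16L)$. We may assume $d\ge L$, since otherwise the claim follows from $n^*\ge1$. Let $D=\lfloor d/L\rfloor$. Random sign vectors and Hoeffding's inequality give a set $\mathcal A$ of $\lfloor e^{D\zeta^2/4}\rfloor$ unit vectors in $\mathbb R^D$ with pairwise inner products in $[-\zeta,\zeta]$. Let $\omega_j=a_j$ be uniform on $\mathcal A$.

Write the first $LD$ coordinates of $\beta$ as $L^{-1/2}(u_1,\ldots,u_L)$. For tables $\pi_j:\mathcal A\to\mathcal A$, $1\le j\le r$, define
$$\phi_0=(1-a_1^\top u_1)_+,\qquad\phi_j=\max_{a\in\mathcal A}\{a^\top u_j-\pi_j(a)^\top u_{j+1}-2\zeta\}_+ .$$
A user is even or odd with equal probability. She holds $f=(2L)^{-1}\sum_j\phi_j$, summed over the $j\in\{0,\ldots,r\}$ of her parity. These terms involve disjoint blocks, so $f$ is convex and 1-Lipschitz in $\beta$. Under $P_J$, her tables satisfy $\pi_j(a_j)=a_{j+1}$ for $j<J$. All other entries are independent and uniform, and are drawn afresh for each user.

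The laws $P_j$ and $P_{j+1}$ differ only for users with the parity of $j$. Under $P_j$, the law of such a user depends only on $a_1,\ldots,a_{j-1}$. With expectations under that law,
$$(P_{j+1}-P_j)\varphi=\tfrac12\big[E\{\varphi\mid\pi_j(a_j)=a_{j+1}\}-E\varphi\big].$$
Since the table entries are independent, the mean square of this quantity over $(a_j,a_{j+1})$ is
$$\frac1{4|\mathcal A|}\sum_{a\in\mathcal A}\operatorname{Var}\big[E\{\varphi\mid\pi_j(a)\}\big]\le\frac{\operatorname{Var}\varphi}{4|\mathcal A|}.$$
Thus Lemma 2 applies with $\kappa_j=|\mathcal A|^{-1/2}$.

Under $P_{r+1}$, every loss vanishes at $u_j=a_j$ $(j\le L)$, which is a point of $\mathcal B$. At any $\beta$, keeping only the true links and telescoping gives
$$Ef(\beta)\ge(4L)^{-1}(1-a_L^\top u_L-2r\zeta).$$
Since $\alpha\le1/(16L)$, an $\alpha$-minimizer has $a_L^\top u_L\ge1/2$.

Fix $u$ with $|u|\le\sqrt L$, and suppose $m$ elements of $\mathcal A$ satisfy $a^\top u\ge1/2$. Summing them gives $m^2/4\le L(m+m^2\zeta)$, so $m\le6L$. Under $P_r$ the output is independent of $a_L$. A protocol that succeeds under every $P_{r+1}$ therefore satisfies
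$$\frac23\le\frac{6L}{|\mathcal A|}+\frac{41nr}{|\mathcal A|^{1/2}}\le\frac{47nL}{|\mathcal A|^{1/2}},$$
which proves (b).

(c) For the upper bound, omit the envelope in (a) and take $N$ of order $\alpha^{-1/2}$. For the lower bound, replace each $f$ in (b) by $\mu f_\mu$ with $\mu=\sqrt{2\alpha}$. This loss is 1-Lipschitz with a 1-Lipschitz gradient. Each $\alpha$-minimizer of its risk is a $\mu$-minimizer of the original risk. ∎

### S2. Proofs of Technical Lemmas

**Proof of Lemma 1:** By (3.3) and Chebyshev's inequality, a group mean differs from $E\ell_z^*(\beta)$ by more than $\xi$ with probability at most $1/4$. By Hoeffding's inequality, the median does so with probability at most $1/(3r|\mathcal G|)$. Hence $|\hat F-F|\le\eta+\xi$ at all candidates, with the stated probability. The point of $\mathcal G$ nearest to $\beta_0$ is a candidate. Its excess risk is at most $\xi$, because $F$ is $M$-Lipschitz. Comparing the output with this point gives the claim. ∎

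**Proof of Lemma 2:** Condition on $T_0$ and fix a record $o_*$. Let $\mathcal T_j^*$ be the law of $T_j$ when every record equals $o_*$. Privacy passes to prefixes of the transcript, and implies that the set of possible transcripts does not depend on the records. For a possible $t_j$, define
$$\varphi_{i,t_j}(o)=\prod_{l\le j}\frac{Q_{il}(s_{il}\mid o,t_{l-1})}{Q_{il}(s_{il}\mid o_*,t_{l-1})}.$$
This is the likelihood ratio for changing record $i$ from $o_*$ to $o$, so it lies in $[e^{-\varepsilon},e^\varepsilon]$. It depends on $t_j$ only through $(t_{j-1},s_{ij})$. Independence of the records gives
$$\mathcal T_j(P)(t_j)=\mathcal T_j^*(t_j)\prod_iP\varphi_{i,t_j}.\tag{S.1}$$

Let $D_j=\mathrm{TV}\{\mathcal T_j(P_j),\mathcal T_j(P_{j+1})\}$ and $D_0=0$. For nonnegative $x_i$ we have $(1-\prod x_i)_+\le\min(1,\sum|1-x_i|)$. Hence
$$D_j\le E_{t_j\sim\mathcal T_j(P_j)}\min\Big\{1,\ e^\varepsilon\sum_i|(P_{j+1}-P_j)\varphi_{i,t_j}|\Big\}.$$
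By (S.1), the conditional probability of $s_{ij}=s$ given $t_{j-1}$ is at most $e^{2\varepsilon}Q_{ij}(s\mid o_*,t_{j-1})$. Therefore
$$D_j\le E_{t_{j-1}\sim\mathcal T_{j-1}(P_j)}\min\{1,G(t_{j-1})\},$$
where
$$G(t_{j-1})=e^{3\varepsilon}\sum_i\sum_sQ_{ij}(s\mid o_*,t_{j-1})\,|(P_{j+1}-P_j)\varphi_{i,(t_{j-1},s)}| .$$

For $j\ge2$, replace $\mathcal T_{j-1}(P_j)$ by $\mathcal T_{j-1}(P_{j-1})$, at a cost of at most $D_{j-1}$. For $j=1$ no replacement is needed. Now $t_{j-1}$ is independent of $(\omega_j,\omega_{j+1})$ given $\omega_1,\ldots,\omega_{j-1}$. Since $|\varphi_{i,t_j}-1|\le2\varepsilon$ and $P_{j+1}-P_j$ annihilates constants, the hypothesis gives
$$ED_j\le ED_{j-1}+2e^3n\varepsilon\kappa_j .$$
Summing over $j$ proves the first claim. For the second, success with probability $2/3$ under both laws forces $D_r\ge1/3$. ∎

**Proof of Lemma 3:** Each correction to the minimizer is produced by an oscillation of the density that cannot be detected until the preceding correction is known. This is a multiscale form of the masking in Kasiviswanathan et al. (2011). The orthogonality argument is that of Blum et al. (1994). Related uses of oscillating functions of a linear form appear in Kalai et al. (2008) and Shamir (2018).

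*Step 1: design and minimizers.* Let $X$ be uniform on $[-1,1]^d$, so that A1 holds by Khintchine's inequality. For a unit vector $u$,
$$E(u^\top X)^2=\tfrac13,\qquad E(u^\top X)^4\le\tfrac13,\qquad E|u^\top X|\ge\tfrac13,\tag{S.2}$$
where the last bound follows from the first two by Hölder's inequality.

Choose two disjoint blocks of $\lfloor d/2\rfloor$ coordinates, called even and odd. For $j\le r$, let $\omega_j=v_j$ be uniform on $\mathcal V$ and placed in the block with the parity of $j$. Let $v_{r+1}$ be $R$ times a fixed coordinate vector in its block. These are integer vectors, so $|v_j^\top x|\le R^2$ on the cube. Put
$$b_j=\sum_{l\le j}\theta^lv_l,\qquad b_0=0,\qquad e_j=y-x^\top b_j .$$
Then $|b_j|<1$, and $|x^\top(b_j-b_1)|\le2R^2\theta^2<1$ for $j\ge1$.

*Step 2: the first distribution.* Let $f_0=\min(\tau,1-\tau)/5$ and $\nu=x^\top b_1$. Let $f_1(y\mid x)$ equal $f_0$ on $[-1,1]\cup[\nu-l_1,\nu+l_2]$ and zero elsewhere. Here $l_1,l_2\ge3$ are the least values for which the masses to the left and right of $\nu$ are $\tau$ and $1-\tau$. They exist because each mass is at most $5f_0$ when $l_1=l_2=3$.

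*Step 3: two auxiliary functions.* For $j\ge2$ there is an odd function $\psi_j$, determined by $v_j$ and depending only on the coordinates of its block, such that
$$|\psi_j|\le1,\qquad\psi_j(x)=0\ \text{ if }|v_j^\top x|>2R,\qquad E\{X\psi_j(X)\}=16\theta v_j .$$
Indeed, the vectors $E\{X\psi(X)\}$ attainable under the other constraints form a convex set. For a unit vector $u$ in the block, take $\psi=\operatorname{sgn}(u^\top x)I(|v_j^\top x|\le2R)$. By (S.2), the support function of the set at $u$ is at least
$$E|u^\top X|-\frac{E|u^\top X\,v_j^\top X|}{2R}\ge\frac16 .$$
So the set contains the open ball of radius $1/6$ in the block, while $|16\theta v_j|\le0.16$.

Let $w$ have period 1, equal $1$ on $(1/4,1/2)$ and $-1$ on $(1/2,3/4)$, and vanish elsewhere in $[0,1]$. Its primitive $W(t)=\int_0^tw$ is even and periodic, takes values in $[0,1/4]$, and has mean $1/16$. Since $v_j^\top X$ is uniform modulo 1, Chebyshev's inequality gives
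$$\bar W_j:=E\{W(v_j^\top X)I(|v_j^\top X|\le2R)\}\ge\tfrac1{16}-\tfrac1{48}=\tfrac1{24}.$$

*Step 4: the later distributions.* For $1\le j\le r$, define
$$g_j(x,y)=\frac{f_0}{48\bar W_j}\,\psi_{j+1}(x)\,w(e_j/\theta^j)\,I(|e_{j-1}|\le2R\theta^j),$$
and let $P_J$ have conditional density $f_J=f_1+\sum_{j<J}g_j$. We check that this is a density. The window contains a whole number of periods, so $\int g_j\,dy=0$. Also $|g_j|\le f_0/2$. The function $g_1$ is supported in $|y|\le1$ and the other $g_j$ in $|e_1|\le3$, and $f_1=f_0$ on both sets.

If $\psi_{j+1}(x)\ne0$, then for all $J\ge j$,
$$|x^\top(b_J-b_j)|\le2R\theta^{j+1}+2R^2\theta^{j+2}\le\theta^j/40 .\tag{S.3}$$
If in addition $g_l(x,y)\ne0$ for some $l>j$, then $|e_{l-1}|\le\theta^j/50$. By (S.3), $|e_j|<\theta^j/4$, and so $g_j(x,y)=0$. The $g_j$ therefore have disjoint supports, and
$$f_1/2\le f_J\le3f_1/2\le1 .\tag{S.4}$$
This also proves A3.

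*Step 5: $b_J$ minimizes the risk under $P_J$.* The gradient of the risk is
$$\nabla F(\beta)=E\big[X\{\Pr(Y<X^\top\beta\mid X)-\tau\}\big].$$
At $\beta=b_J$, the terms $f_1$ and $-\tau$ together contribute $f_0(b_J-b_1)/3$.

Fix $j<J$. By (S.3), $g_j(x,\cdot)$ vanishes between $x^\top b_j$ and $x^\top b_J$. Put $m=v_j^\top x$ and $u=e_{j-1}/\theta^j$, so that $e_j/\theta^j=u-m$. Then
$$
\begin{aligned}
\int_{-\infty}^{x^\top b_J}g_j\,dy&=\frac{f_0\theta^j\psi_{j+1}(x)}{48\bar W_j}\int_{-2R}^{2R}I(u<m)\,w(u-m)\,du\\
&=-\frac{f_0\theta^j\psi_{j+1}(x)}{48\bar W_j}\,W(m)\,I(|m|\le2R).
\end{aligned}
$$
The functions $\psi_{j+1}$ and $m$ use disjoint blocks, and $E\psi_{j+1}(X)=0$. So $g_j$ contributes $-f_0\theta^{j+1}v_{j+1}/3$ to the gradient. These contributions sum to $-f_0(b_J-b_1)/3$, and hence $\nabla F(b_J)=0$.

For $\beta\in\mathcal B$ and a unit vector $u$, (S.2) and (S.4) give
$$
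\begin{aligned}
E\{f_J(X^\top\beta\mid X)(u^\top X)^2\}&\ge\frac{f_0}2E\Big[(u^\top X)^2\Big\{1-\frac{(X^\top(\beta-b_1))^2}{9}\Big\}\Big]\\
&\ge\frac{f_0}2\Big(\frac13-\frac4{27}\Big)\ge\frac{f_0}{12}.
\end{aligned}
$$
Taylor's formula with integral remainder yields A2 with $\lambda=f_0/24=\lambda_\tau$. This proves (i). Property (ii) follows from $|b_{r+1}-b_r|=R\theta^{r+1}$.

*Step 6: the oscillation is hidden.* Distinct $v,v'\in\mathcal V$ are linearly independent integer vectors. Thus $(v^\top X,v'^\top X)$ is uniform modulo $\mathbb Z^2$, since all its nontrivial Fourier coefficients vanish. For each real $u$, the functions $x\mapsto w(u-v^\top x)$, $v\in\mathcal V$, are therefore orthogonal, with norms at most 1.

Fix $|\varphi|\le1$ and condition on $v_1,\ldots,v_{j-1},v_{j+1}$. The function
$$\Phi_u(x)=\varphi(x,\,x^\top b_{j-1}+\theta^ju)\,\psi_{j+1}(x)$$
is bounded by 1 and does not depend on $v_j$. We have
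$$|(P_{j+1}-P_j)\varphi|\le\frac{f_0\theta^j}{2}\int_{-2R}^{2R}\big|E\{\Phi_u(X)\,w(u-v_j^\top X)\}\big|\,du .$$
By Bessel's inequality, the integrand averages to at most $|\mathcal V|^{-1/2}$ over $v_j$. We may take $\kappa_j=R\theta^j|\mathcal V|^{-1/2}$, which proves (iii).

Finally, use the density of Step 2 with $b_1=\pm(t,0,\ldots,0)$. It is then uniform on $[\nu-\tau/f_0,\nu+(1-\tau)/f_0]$. The argument of Step 5 gives (i), with minimizer $b_1$. The two laws are at $L_1$ distance at most $4f_0t\le t$. ∎

**Proof of Lemma 4:** We have $H(a,b)=\prod_{l=1}^a(1+b/l)$. This formula, the inequality $1+jx\le(1+x)^j$ and symmetry give the first two claims. For $a\le b$ we also have
$$H(a,b)\le\{e(1+b/a)\}^a\le(1+b/a)^{3a}.$$
Put $D=\lfloor d/2\rfloor-1$ and $s=R^2-1$. If $s\le D$, choosing $s$ of the free coordinates to be $\pm1$ gives $|\mathcal V|\ge2^s\binom Ds\ge(1+D/s)^s$. If $s>D$, then $|\mathcal V|\ge(2\lfloor\sqrt{s/D}\rfloor+1)^D\ge(1+s/D)^{D/2}$. In both cases $|\mathcal V|\ge H(D,s)^{1/6}$. ∎

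## References

Arjevani, Y. and Shamir, O. (2015). Communication complexity of distributed convex learning and optimization. *NeurIPS*.

Blum, A., Furst, M., Jackson, J., Kearns, M., Mansour, Y. and Rudich, S. (1994). Weakly learning DNF and characterizing statistical query learning using Fourier analysis. *STOC*.

Cai, T. T. and Low, M. G. (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. *Annals of Statistics* 39.

Chen, X., Liu, W. and Zhang, Y. (2019). Quantile regression under memory constraint. *Annals of Statistics* 47.

Dagan, Y. and Feldman, V. (2020). Interaction is necessary for distributed learning with privacy or communication constraints. *STOC*.

Daniely, A. and Feldman, V. (2019). Locally private learning without interaction requires separation. *NeurIPS*.

Duchi, J. C., Jordan, M. I. and Wainwright, M. J. (2018). Minimax optimal procedures for locally private estimation. *Journal of the American Statistical Association* 113.

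Joseph, M., Mao, J., Neel, S. and Roth, A. (2019). The role of interactivity in local differential privacy. *FOCS*.

Joseph, M., Mao, J. and Roth, A. (2020). Exponential separations in local differential privacy. *SODA*.

Kalai, A. T., Klivans, A. R., Mansour, Y. and Servedio, R. A. (2008). Agnostically learning halfspaces. *SIAM Journal on Computing* 37.

Kasiviswanathan, S. P., Lee, H. K., Nissim, K., Raskhodnikova, S. and Smith, A. (2011). What can we learn privately? *SIAM Journal on Computing* 40.

Lan, G. (2012). An optimal method for stochastic composite optimization. *Mathematical Programming* 133.

Ma, H., Peng, L. and Fu, H. (2018). Quantile regression of latent longitudinal trajectory features. arXiv:1806.06799.

Nakamura, T. (1990). Corrected score function for errors-in-variables models: methodology and application to generalized linear models. *Biometrika* 77.

Shamir, O. (2018). Distribution-specific hardness of learning neural networks. *Journal of Machine Learning Research* 19.

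Smith, A., Thakurta, A. and Upadhyay, J. (2017). Is interaction necessary for distributed private learning? *IEEE Symposium on Security and Privacy*.

Stefanski, L. A. (1989). Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. *Communications in Statistics, Theory and Methods* 18.

Wang, D., Gaboardi, M., Smith, A. and Xu, J. (2020). Empirical risk minimization in the non-interactive local model of differential privacy. *Journal of Machine Learning Research* 21.

Wang, H. J., Stefanski, L. A. and Zhu, Z. (2012). Corrected-loss estimation for quantile regression with covariate measurement errors. *Biometrika* 99.

Woodworth, B. and Srebro, N. (2016). Tight complexity bounds for optimizing composite objectives. *NeurIPS*.

Zheng, K., Mou, W. and Wang, L. (2017). Collect at once, use effectively: making non-interactive locally private learning possible. *ICML*.
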